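\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ha}{\hat a}
\newcommand{\dha}{\dot{\hat a}}
\newcommand{\sd}{\mathsf d}
\newcommand{\diverg}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\title{Langevin Dynamics of Vortices in a Ginzburg-Landau Equation with Thermal Noise}
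\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the planar parabolic Ginzburg-Landau equation with a complex noise of fixed temperature $T$. The noise is white in time and has correlation length $\eps^\gamma$, where $\eps$ is the core size and $\gamma>0$ is small. We prove that, up to the first collision, the vortices converge to the Langevin dynamics of the renormalized energy. They are driven by independent Brownian motions, and their temperature is $\gamma T$. The proof passes through a motion law with memory that is accurate up to a power of $\eps$.
\end{abstract}
\maketitle

\section{Introduction and statement of the results}

Vortices in a superfluid or superconducting film at positive temperature are commonly modelled as Brownian particles with Coulomb interaction \cite{AHNS}. We derive this model from a stochastic equation for the order parameter.

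Let $D\subset\R^2$ be smooth, bounded and simply connected, and let $g\in C^\infty(\partial D,\mathbb S^1)$. We consider
\begin{equation}\label{SGL}
du_\eps=f_\eps(u_\eps)\,dt+\sqrt{2T}\,u_\eps\,\big(e^{\delta^2\Delta}d\cB_t\big),\qquad u_\eps|_{\partial D}=g,\qquad \delta=\eps^\gamma,
\end{equation}
where $f_\eps(u)=\Delta u+\eps^{-2}(1-|u|^2)u$. Here $\cB=\cB^1+i\cB^2$, with independent cylindrical Wiener processes $\cB^1,\cB^2$ on $L^2(D;\R)$, and $e^{t\Delta}$ is the Dirichlet heat semigroup. Thus the forcing is a complex space-time white noise, cut off at the length $\delta$ in the frame of the order parameter. The It\^o and Stratonovich forms of \eqref{SGL} coincide. The numbers $T,\gamma>0$ do not depend on $\eps$. We write $L=\log(1/\eps)$.

Fix degrees $d_1,\dots,d_n\in\{\pm1\}$ with sum $\deg g$, and let $\cA$ be the set of $n$-tuples of distinct points of $D$. For $a\in\cA$, let $e^{i\theta_a}$ be the canonical harmonic map and $W(a)$ the renormalized energy \cite{BBH}. The latter equals $-\pi\sum_{j\ne k}d_jd_k\log|a_j-a_k|$ up to a function that is smooth in $D^n$. Let $U(y)=\varrho(|y|)y/|y|$ be the radial solution of $f_1(U)=0$ with $\varrho(\infty)=1$. Fix a smooth nonincreasing $\chi$ that equals $1$ on $[0,1/2]$ and $0$ on $[1,\infty)$, and put
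\[
\varrho_\eps(s)=1-\chi(Ls)\big(1-\varrho(s/\eps)\big),\qquad \rho_a(x)=\prod\nolimits_j\varrho_\eps(|x-a_j|),\qquad V_a=\rho_ae^{i\theta_a}.
\]
The initial datum is $u_\eps(0)=V_{a^0}$, with $a^0\in\cA$. We locate the vortices through the Jacobian $J(u)=\det\nabla u$. The limiting system is
\begin{equation}\label{SDE}
db_j=-\frac1\pi\,\partial_{a_j}W(b)\,d\tau+\sqrt{\frac{2\gamma T}{\pi}}\;dB_j(\tau),\qquad b(0)=a^0 .
\end{equation}

\begin{theorem}\label{main}
There is an absolute constant $c_0>0$ such that the following holds if $\gamma(1+\sqrt T)\le c_0$. Let $\tau_*>0$ and let $\mathcal C\subset\cA$ be a compact neighborhood of $a^0$. For every small $\eps$ there are independent standard planar Brownian motions $B^\eps_1,\dots,B^\eps_n$ such that
\[
\sup_{\tau\le\tau^\eps}\Big\|J(u_\eps(L\tau))-\pi\sum_{j=1}^nd_j\delta_{b_j^\eps(\tau)}\Big\|_{(C_0^{0,1}(D))^*}\xrightarrow[\eps\to0]{}0\qquad\text{in probability}.
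\]
Here $b^\eps$ is the solution of \eqref{SDE} driven by $B^\eps$, and $\tau^\eps$ is the minimum of $\tau_*$ and its exit time from $\mathcal C$.
\end{theorem}

The law of $b^\eps$ does not depend on $\eps$. Hence the vortices converge in law to the solution of \eqref{SDE} until it reaches a collision or the boundary. This diffusion is reversible for the weight $\exp(-W/\gamma T)$, so the vortices obey an Einstein relation at temperature $\gamma T$. Every $T>0$ is allowed if $\gamma$ is small, and every positive value of $\gamma T$ occurs. The factor $\gamma$ has a simple meaning: all scales between $\eps$ and $1$ contribute equally to the friction, but only those between $\delta$ and $1$ are heated.

For vortices of one sign, the result is global in time and yields the Coulomb gas.

\begin{corollary}\label{gibbs}
Suppose in addition that all $d_j=1$ and $\gamma T\le\pi$. Then \eqref{SDE} has a global solution, and the convergence in Theorem~\ref{main} holds in law on every interval $[0,\tau_*]$. As first $\eps\to0$ and then $\tau\to\infty$, $J(u_\eps(L\tau))$ converges in law to $\pi\sum_j\delta_{b_j}$, where $b$ has density proportional to $\exp(-W(b)/\gamma T)$.
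\end{corollary}

Theorem~\ref{main} rests on a finer description at positive $\eps$. The thermal part of the phase is the Gaussian field
\begin{equation}\label{phi}
\phi(t)=\sqrt{2T}\int_0^te^{(t-s+\delta^2)\Delta}\,d\cB^2_s .
\end{equation}
Let $p^D_t$ be the Dirichlet heat kernel, $G_t=\int_t^\infty p_s^D\,ds$ and $r=\eps^{9/10}$. We define a friction coefficient and a memory kernel by
\begin{gather*}
m=\pi\int_0^\infty\Big(\varrho_\eps'(s)^2+\frac{\varrho_\eps(s)^2-1+e^{-s^2/4r^2}}{s^2}\Big)s\,ds=\pi\log\frac r\eps+O(1)=\frac{\pi L}{10}+O(1),\\
\Gamma_{jk}(s;x,y)=4\pi^2d_jd_k\,\nabla_x^\perp\otimes\nabla_y^\perp G_{s+r^2}(x,y).
\end{gather*}
Let $\cA_\ell$ consist of the configurations whose points are at distance at least $4\ell$ from each other and from $\partial D$.

\begin{theorem}\label{memory}
Let $\gamma\le c_0$, $T\ge0$, $t_*=L\tau_*$ and $a^0\in\cA_{2\ell}$, with $\ell\in(0,1]$. For small $\eps$ there are a stopping time $t_0\le t_*$, an adapted $C^1$ path $a$ starting at $a^0$, and a real field $\psi$, such that for $t\le t_0$
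\begin{equation}\label{close}
\big\|u_\eps-e^{i(\phi+\psi)}V_{a}\big\|_{L^\infty}+\Big\|J(u_\eps)-\pi\sum\nolimits_jd_j\delta_{a_j}\Big\|_{(C_0^{0,1})^*}\le\eps^{1/4}
\end{equation}
and
\begin{equation}\label{mem}
m\dot a_j+\sum_k\int_0^t\Gamma_{jk}(t-s;a_j(t),a_k(s))\,\dot a_k(s)\,ds=-\partial_{a_j}W(a)-2\pi d_j\nabla^\perp\phi(t,a_j)+\mathsf e_j ,
\end{equation}
where $\|\mathsf e\|_{L^2(0,t_0)}\le\eps^{1/50}$. Outside an event whose probability tends to zero, one of the following holds: $t_0=t_*$; or $a(t_0)\in\partial\cA_\ell$; or $|a_j(t_0)-a_j(s)|=\ell$ for some $j$ and some $s\in[t_0-\ell^2,t_0]$.
\end{theorem}

The integral in \eqref{mem} is the force exerted by the wake $\psi$ that the moving vortices leave in the phase. By \eqref{close}, the noise creates no additional vortices.

Our starting point is the work of Chugreeva and Melcher \cite{CM}. They consider a smooth convective noise, prove tightness of the Jacobians, characterize the limit points, and ask for a stochastic motion law. In the law they conjecture, all vortices are carried by one random flow that is already present in the equation. We address the question for thermal noise. Here the Brownian motions of the vortices emerge only in the limit.

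Without noise, \eqref{SDE} is due to Lin \cite{Lin} and to Jerrard and Soner \cite{JS}; collisions are treated in \cite{BOS,Se}. The force $-2\pi d_j\nabla^\perp\phi$ is of Lorentz type, as derived by Tice \cite{Ti} for applied currents. These works and \cite{CM} rely on an energy bound of order $L$. No such bound is available for \eqref{SGL}: the expected Dirichlet energy of $\phi$ is of order $T\eps^{-2\gamma}$. The effect of the wake on the mobility was found formally by Pismen and Rodriguez \cite{PR}. Thermal vortex motion is simulated in \cite{DDG,NN}, and systems like \eqref{SDE} are studied in their own right, for instance in \cite{vMT}. The closest rigorous results that we know concern the Brownian motion of a kink in one dimension, due to Funaki \cite{Fu} and to Brassesco, De Masi and Presutti \cite{BDP}. A kink has a spectral gap and therefore no long memory. We know of no earlier rigorous derivation of \eqref{SDE}.

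The proof has two parts. In Section~\ref{sec:memory} we prove Theorem~\ref{memory} pathwise. We create a spectral gap by continuously moving the low frequencies of the phase of the remainder into $\psi$. This device resembles nudging in data assimilation \cite{AOT}.

In Sections~\ref{sec:free} and~\ref{sec:limit} we pass to the limit in \eqref{mem}. The velocities there are of order $\eps^{-\gamma}$, and the nonlinear terms are only logarithmically smaller. Thus their absolute size is of no help. We view the noise from the vortex, in the spirit of \cite{KV}. In this frame the velocity is, with high probability, a Lipschitz function of the noise. The nonlinear errors have mean zero by symmetry, and the Gaussian Poincar\'e inequality controls their fluctuations. Spectral gap inequalities are used similarly in stochastic homogenization \cite{GO}. The wake is controlled through the L\'evy area of the path, as in rough path theory \cite{FH}.

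The constant $c_0$ is small, and we do not reach the endpoint $\gamma=1$. We also do not treat additive noise, unprepared data or collisions.

\section{Preliminaries}

\subsection{Notation}
We write $(u,v)$ for the real scalar product in $\mathbb C$, and $\langle\cdot,\cdot\rangle$, $\|\cdot\|$ for the real scalar product and the norm of $L^2$. We put $y^\perp=(-y_2,y_1)$. The parameter $\eps$ is always small, depending on all fixed data. We use the scales
\[
N=\log(1/\delta)=\gamma L,\quad \Lambda=\delta^{-10},\quad \vt=\eps^{1/20},\quad r=\eps\vt^{-2},\quad R=\eps\vt^{-3},\quad \kappa=R^{-2},
\]
and the smoothing operator $P=e^{R^2\Delta}$.

The notation $X\lesssim Y$ means $X\le C\Lambda^kY$, where $k$ is absolute and $C$ is independent of $\eps$. It absorbs powers of $L$. It is used finitely often, and we take $c_0$ so small that all the factors $\Lambda^k$ are at most $\vt^{-1/2}$.

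For a function $F$ on the time interval under consideration, extended by zero to $t<0$, we set
\[
[F]=\sup_t\Big(\kappa\int_{t-1/\kappa}^t|F|^2\Big)^{1/2},\qquad \overline F(t)=\int_0^t\kappa e^{-\kappa s}F(t-s)\,ds .
\]
Then $[k*F]\le\|k\|_{L^1}[F]$ and $\sup|\overline F|\le2[F]$.

\subsection{Heat kernels}
We recall that $\|e^{t\Delta}\|_{L^1\to L^2}\le Ct^{-1/2}$, $\|\Delta e^{t\Delta}\|_{L^2\to L^2}\le 1/t$ and $\|\nabla^ke^{t\Delta}\|_{L^2\to L^\infty}\le Ct^{-(k+1)/2}e^{-ct}$. By duality, $\|e^{t\Delta}\diverg\|_{L^1\to L^2}\le C/t$. If $\varphi$ vanishes on $\partial D$ and $t\le1/2$, integration of $\Delta e^{s\Delta}\varphi$ over $s>t$ gives
\begin{equation}\label{heat}
\|\nabla e^{t\Delta}\varphi\|_\infty\le C\min\big\{t^{-1/2}\|\nabla\varphi\|,\,|\log t|\,\|\Delta\varphi\|\big\},\qquad\|\nabla^2e^{t\Delta}\varphi\|_\infty\le Ct^{-1/2}\|\Delta\varphi\|.
\end{equation}

Let $\mathsf p_t(x)=\chi(t/\ell^2)\chi(|x|/\ell)(4\pi t)^{-1}e^{-|x|^2/4t}$ and $\mathsf g_t=\int_t^\infty\mathsf p_s\,ds$. Put
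\[
\Gamma(s,x)=-4\pi^2\,\nabla^\perp\otimes\nabla^\perp\mathsf g_{s+r^2}(x),\qquad\Xi(s,x)=2\pi\sqrt{2T}\,\nabla^\perp\mathsf p_{s+\delta^2}(x).
\]
Both vanish unless $s\le\ell^2$ and $|x|\le\ell$. By scaling, the following bounds hold with absolute constants:
\begin{equation}\label{kernels}
\begin{gathered}
|\partial_s^i\nabla^j\Gamma|\le C(s+r^2)^{-1-i-j/2},\qquad|\nabla^j\Xi|\le C\sqrt T(s+\delta^2+|x|^2)^{-(j+3)/2},\\
|\widehat\Xi(s,\xi)|\le C\sqrt T\,|\xi|\,\big(1+(s+\delta^2)|\xi|^2\big)^{-4}.
\end{gathered}
\end{equation}
We have $\Gamma(s,0)=k_0(s)I$, with $k_0(s)=\frac\pi2\int_{s+r^2}^\infty\chi(t/\ell^2)t^{-2}dt$. This function is nonnegative, nonincreasing and convex, so it is of positive type. Thus
\begin{equation}\label{k0}
\int_0^te\cdot(k_0*e)\ge0\quad\text{for all }e\in L^2(0,t),\qquad m+\int_0^\infty k_0=\pi L+O(1).
\end{equation}

Let $D_\ell=\{x\in D:\dist(x,\partial D)\ge2\ell\}$. The difference $p_t^D(x,y)-\mathsf p_t(x-y)$ is smooth on $[0,\infty)\times D_\ell\times\overline D$, and all its derivatives are $O(e^{-ct})$. Therefore
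\begin{equation}\label{split}
\Gamma_{jk}(s;x,y)=d_jd_k\Gamma(s,x-y)+\Gamma_{jk}^{\rm reg}(s;x,y)\qquad(x,y\in D_\ell),
\end{equation}
where $\Gamma^{\rm reg}_{jk}$ and its derivatives are $O(e^{-cs})$, uniformly in $\eps$.

\begin{lemma}\label{volterra}
Let $v$ be continuous on $[0,t_1]\subset[0,t_*]$, with $[v]\le\Lambda^2$. Put $x_t=\int_0^tv$ and
$F(t)=mv(t)+\int_0^t\Gamma(t-s,x_t-x_s)v(s)\,ds$.
Then $[v]\le4[F]/m$ and $\sup|v|\le4\sup|F|/m$.
\end{lemma}

\begin{proof}
The kernel $k(s)=\pi/(2(s+r^2))$ is completely monotone. The resolvent of such a kernel is nonnegative and has integral at most one (\cite{GLS}, Chapter~5, Theorem~3.1). Hence the inverse of $m+k*$ has norm at most $2/m$ in both norms. Since $|x_t-x_{t-s}|\le\Lambda^2(s+R^2)$, \eqref{kernels} gives
\[
|\Gamma(s,x_t-x_{t-s})-k_0(s)I|\le C\min\big\{(s+r^2)^{-1},\ \Lambda^2(s+R^2)(s+r^2)^{-3/2}\big\}\mathbf 1_{s\le1}.
\]
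The right-hand side has integral at most $CN$, with $C$ absolute. Also $\int_0^{t_*}|k-k_0|=O(\log L)$. The sum is at most $m/4$ if $c_0$ is small, and the claim follows.
\end{proof}

\subsection{The vortex ansatz}\label{sec:ansatz}
Let $a$ range over a compact subset of $\cA$. We drop the index $a$ and put $\sd(x)=\eps+\min_j|x-a_j|$. Near $a_j$ we write $y=x-a_j$ and $\theta=d_j\arg y+h_j$, with $h_j$ harmonic. By \cite{BBH}, Chapter~VIII,
\begin{equation}\label{gradW}
\partial_{a_j}W=2\pi d_j\nabla^\perp h_j(a_j).
\end{equation}
For $|y|\le1/(2L)$ we have $V=e^{ih_j}U_j$, where $U_j$ is $U(y/\eps)$ or its conjugate. There, $f_\eps(V)=e^{ih_j}(2i\nabla h_j\cdot\nabla U_j-|\nabla h_j|^2U_j)$. Let $\partial$ denote a derivative in $x$ or $a$. The standard decay of $\varrho$ gives
\begin{equation}\label{ansatz}
|\partial^kV|\le C\sd^{-k},\quad|\partial^k(1-\rho)|\le C\eps^2\sd^{-2-k},\quad|f_\eps(V)|\lesssim\sd^{-1},\quad|\partial_af_\eps(V)|\lesssim\sd^{-2}.
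\end{equation}

The field $K_j=-\partial_{a_j}\theta$ vanishes on $\partial D$ and differs from $d_jy^\perp/|y|^2$ by a harmonic function. Hence $K_j=2\pi d_j\nabla^\perp_{a_j}G_0(\cdot,a_j)$. It follows that
\begin{equation}\label{K}
\langle K_j,\Delta\varphi\rangle=-2\pi d_j\nabla^\perp\varphi(a_j)\ \text{ if }\varphi|_{\partial D}=0,\qquad\|\partial_a^k\Delta e^{t\Delta}K_j\|\le Ct^{-1-k/2}e^{-ct}.
\end{equation}

We write $f_\eps(V+\eta)=f_\eps(V)+\mathcal L\eta+\mathsf N(\eta)$ with $\mathcal L$ linear, so that $|\mathsf N(\eta)|\le C\eps^{-2}|\eta|^2$ for $|\eta|\le3$. We set $Q(\eta)=-\langle\mathcal L\eta,\eta\rangle$, $Z_{jl}=\chi(|y|/\eps)e^{ih_j}\partial_lU_j$, and
\[
\|\eta\|_0^2=\|\nabla\eta\|^2+\eps^{-2}\|(V,\eta)\|^2+\|\eta/\sd\|^2,\qquad\|\eta\|_X^2=\|\eta\|_0^2+\kappa\|\eta\|^2 .
\]

\begin{lemma}\label{coercive}
Let $\eta\in H_0^1(D;\mathbb C)$ be orthogonal to all $Z_{jl}$, and let $q=(iV,\eta)$. Then $Q(\eta)+\kappa\langle Pq,q\rangle\ge cL^{-3}\|\eta\|_X^2$.
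\end{lemma}

\begin{proof}
Let $Q_U(\xi)=\int_{\R^2}|\nabla\xi|^2-(1-|U|^2)|\xi|^2+2(U,\xi)^2$. We use the nondegeneracy of $U$ \cite{DFK} in the form of \cite{CP}, Proposition~1.3. It provides $R_0>5$ with the following property. If $\xi=U\varphi\in H^1$ has compact support and
$\int_{B_{R_0}}(\xi,\partial_1U)=\int_{B_{R_0}}(\xi,\partial_2U)=\int_{B_{R_0}\setminus B_{R_0/2}}\operatorname{Im}\varphi=0$, then
\begin{equation}\label{CP}
\|\xi\|^2_{H^1(B_{10})}+\int_{|y|>5}|\nabla\varphi|^2+(\operatorname{Re}\varphi)^2+\frac{|\varphi|^2}{|y|^2\log^2|y|}\le CQ_U(\xi).
\end{equation}

Let $\xi\in H_0^1(B_{1/\eps})$ be orthogonal to $\chi(|y|)\partial_lU$, $l=1,2$. Choose $Z$ in the span of $\partial_1U,\partial_2U,iU$ so that $\xi-Z$ satisfies the three conditions above. Take cutoffs $\beta_k$ that equal $1$ on $B_{2/\eps}$, with $\|\nabla\beta_k\|\to0$. Since $Z$ is a bounded solution of the linearized equation,
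\[
Q_U(\xi-\beta_kZ)=Q_U(\xi)+\int|\nabla\beta_k|^2|Z|^2\longrightarrow Q_U(\xi).
\]
So the left-hand side of \eqref{CP} for $\xi-Z$, restricted to $B_{2/\eps}$, is at most $CQ_U(\xi)$. The orthogonality of $\xi$ then bounds the coefficients of $\partial_lU$ in $Z$ by $CQ_U(\xi)^{1/2}$. The last term of \eqref{CP} on $B_{2/\eps}\setminus B_{1/\eps}$ bounds the coefficient of $iU$ by $CLQ_U(\xi)^{1/2}$. Hence
\[
\int|\nabla\xi|^2+(U,\xi)^2+(1+|y|)^{-2}|\xi|^2\le CL^3Q_U(\xi).
\]

Take a partition $\sum_{j=0}^n\chi_j^2=1$ with $|\nabla\chi_j|\le CL$. For $j\ge1$, let $\chi_j$ equal $1$ on $B_{1/4L}(a_j)$ and vanish outside $B_{1/2L}(a_j)$. We have $Q(\eta)=\sum_jQ(\chi_j\eta)-\sum_j\|\eta\nabla\chi_j\|^2$. We apply the last estimate to the rescaled functions $e^{-ih_j}\chi_j\eta$. On the support of $\chi_0$ we use $\eps^{-2}(1-\rho^2)+\sd^{-2}\le CL^2$. This gives $Q(\eta)\ge cL^{-3}\|\eta\|_0^2-CL^3\|\eta\|^2$. Finally,
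\[
\|\eta\|^2\le\|q\|^2+C\eps^2\|\eta\|_0^2,\qquad\|q\|^2\le\langle Pq,q\rangle+R^2\|\nabla q\|^2,\qquad\|\nabla q\|\le C\|\eta\|_0 .
\]
Thus $\|\eta\|_X^2\le C(\|\eta\|_0^2+\kappa\langle Pq,q\rangle)$. The term $L^3\|\eta\|^2\le L^3R^2\|\eta\|_X^2$ is absorbed.
\end{proof}

\subsection{Solution}\label{sec:solution}
Let $d\zeta=-2\eps^{-2}\zeta\,dt+\sqrt{2T}e^{\delta^2\Delta}d\cB^1$, with $\zeta(0)=0$. Let $\psi$ be real and differentiable in time, put $\Phi=\phi+\psi$, and write $u_\eps=e^{\zeta+i\Phi}v$. By It\^o's formula, \eqref{SGL} is equivalent to
\begin{equation}\label{veq}
\partial_tv=f_\eps(v)+2i\nabla\Phi\cdot\nabla v+\mu v-iSv+\mathcal J,
\end{equation}
where $S=\partial_t\psi-\Delta\psi$, $\mathcal J=2\nabla\zeta\cdot(\nabla v+iv\nabla\Phi)$, and
\[
\mu=\mu_0+\eps^{-2}(e^{2\zeta}-1)(1-|v|^2),\qquad\mu_0=\Delta\zeta+|\nabla\zeta|^2-|\nabla\Phi|^2+\eps^{-2}(1+2\zeta-e^{2\zeta}).
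\]
We denote by $w$ the function $v$ for $\psi=0$. It solves a semilinear parabolic equation with H\"older continuous coefficients, and
\[
\tfrac12(\partial_t-\Delta)|w|^2\le\nabla\zeta\cdot\nabla|w|^2+(\mu_0+|\nabla\phi|^2)|w|^2+\eps^{-2}e^{2\zeta}(1-|w|^2)|w|^2.
\]
The maximum principle bounds $w$ on finite time intervals. So there is a unique global solution $w\in C^1_tL^2\cap C_tH^2$. It is adapted, and it defines $u_\eps$.

By Weyl's law, $e^{\delta^2\Delta}:L^2\to H^5$ has Hilbert-Schmidt norm $O(\delta^{-6})$. We apply the Gaussian form of Kolmogorov's criterion on intervals of length $1$ for $\phi$ and $\eps^2$ for $\zeta$, and take a union bound. This shows that
\begin{equation}\label{noise}
\|\phi\|_{C^{1/3}([0,t];C^3(\overline D))}+\eps^{-1}\|\zeta\|_{C([0,t];C^3(\overline D))}<\Lambda
\end{equation}
holds for $t=t_*$ with probability tending to one. As long as \eqref{noise} holds, the maximum principle gives $|w|\le2$. Parabolic estimates on cylinders of size $\eps$ then give $|\nabla w|\le C/\eps$.

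\section{The motion law with memory}\label{sec:memory}

\begin{proof}[Proof of Theorem~\ref{memory}]
In this proof, $O(X)$ denotes a function $F$ of time with $[F]\lesssim X$. We often use $R^2/\eps=\vt^{14}$ and $r/R=\eps R/r^2=\vt$.

\emph{Step 1: the decomposition.}
Suppose that $\|v-V_a\|\le2\eps^{3/2}$. The map $\ha\mapsto(\langle v-V_{\ha},Z_{jl}(\ha)\rangle)_{j,l}$ has derivative $cI+o(1)$, with $c>0$, for $|\ha-a|\le C\eps^{3/2}$. It has a unique zero $\ha$ there, which depends smoothly on $v$. We take $v=e^{-i\psi}w$ and write
\[
V=V_{\ha},\qquad\eta=v-V,\qquad q=(iV,\eta),\qquad\Psi=\psi+q .
\]
All objects of Section~\ref{sec:ansatz} now refer to $\ha$. We define $a$ and $\psi$ by
\begin{equation}\label{nudge}
\dot a=\kappa(\ha-a),\qquad\partial_t\psi=\kappa(P\Psi-\psi),\qquad a(0)=a^0,\quad\psi(0)=0 .
\end{equation}
Given $w$, this is an ordinary differential equation in $\R^{2n}\times(H^2\cap H^1_0)$, and its solution is adapted. We note that $\dot a=\overline{\dha}$ and $\psi=\overline{P\Psi}$.

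Let $t_0$ be the first time at which \eqref{noise} fails or one of the three alternatives of the theorem occurs. We work on an initial interval, not extending beyond $t_0$, on which
\begin{equation}\label{boot}
\|v-V_a\|\le\eps^{3/2},\qquad[\dot a]\le\Lambda^2,\qquad\big[\|\Delta P^{1/2}\Psi\|\big]\le\Lambda^3 .
\end{equation}
We shall prove that these inequalities are then strict. By continuity, the solution of \eqref{nudge} exists and satisfies them up to $t_0$.

From \eqref{boot}, \eqref{heat} and \eqref{noise} we get
\begin{equation}\label{coeff}
\begin{gathered}
\|\Delta\psi\|+\|\nabla\Phi\|_\infty+\|\mu\|\lesssim1,\qquad\|\nabla^2\Phi\|_\infty+\|\nabla\mu_0\|_\infty\lesssim1/R,\\
\|\mu\|_\infty\lesssim1/\eps,\qquad\|\mathcal J\|\lesssim\eps(1+\|\nabla\eta\|).
\end{gathered}
\end{equation}
Moreover $S=\kappa Pq+S'$, where $S'=\kappa(P-1)\psi-\Delta\psi$ satisfies $\|S'\|+R\|S'\|_\infty\lesssim1$.

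\emph{Step 2: the remainder.}
Let $\xi=V-V_a$ and $\tilde\eta=v-V_a=\eta+\xi$. Then $\|\xi\|\lesssim|\ha-a|=R^2|\dot a|$. We have $\mathcal L\xi=f_\eps(V)-f_\eps(V_a)+\mathsf N(-\xi)$ and $\|\mathsf N(-\xi)\|\le C\eps^{-3}|\ha-a|^2\le C$. Thus $\|\mathcal L\xi\|\lesssim1$.

We test \eqref{veq} with $\tilde\eta$. The two main terms are
\[
\langle\mathcal L\eta,\tilde\eta\rangle=-Q(\eta)+\langle\eta,\mathcal L\xi\rangle,\qquad
-\kappa\langle i(Pq)v,\tilde\eta\rangle=-\kappa\langle Pq,q\rangle-\kappa\langle Pq,(iv,\xi)\rangle.
\]
For the others we use \eqref{ansatz}, \eqref{coeff} and $\|\eta\|_{L^4}^2\le C\|\eta\|\|\nabla\eta\|$. We obtain
\begin{multline*}
\tfrac12\tfrac d{dt}\|\tilde\eta\|^2+Q(\eta)+\kappa\langle Pq,q\rangle
\lesssim(1+|\dot a|)(\|\eta\|+\|\xi\|)+(1+\eps^{-2}\|\eta\|)\|\nabla\eta\|\|\tilde\eta\|\\
\lesssim R(1+|\dot a|)\|\eta\|_X+R^2(1+|\dot a|^2)+\vt^7\|\eta\|_X^2 .
\end{multline*}
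The last step uses $\|\eta\|\le R\|\eta\|_X$ and $\|\tilde\eta\|\le\eps^{3/2}$. Lemma~\ref{coercive} yields
\[
\tfrac d{dt}\|\tilde\eta\|^2+\Lambda^{-1}\|\eta\|_X^2\lesssim R^2(1+|\dot a|^2).
\]
Since $\kappa\|\tilde\eta\|^2\le2\|\eta\|_X^2+2\kappa\|\xi\|^2$ and $\tilde\eta(0)=0$, Gronwall's lemma gives $\|\tilde\eta\|\lesssim R^2$. Also $|\ha-a|\le C\|\tilde\eta\|$. Hence
\begin{equation}\label{eta}
\|\eta\|+|\ha-a|\lesssim R^2,\qquad\big[\|\eta\|_X\big]\lesssim R,\qquad|\dot a|+\|S\|+R\|S\|_\infty\lesssim1 .
\end{equation}
Differentiating $\langle\eta,Z_{jl}\rangle=0$ gives $|\dha|\le C\max|\langle\partial_tv,Z_{jl}\rangle|\lesssim1+\eps^{-1}\|\eta\|_X$. Therefore
\begin{equation}\label{speed}
[\dha]\lesssim\vt^{-3}.
\end{equation}

\emph{Step 3: the wake.}
A direct computation gives $(i\partial_tV,V)=\rho^2\sum_k\dha_k\cdot K_k$ and
\[
(iV,f_\eps(v))=\Delta q-2\diverg(i\nabla V,\eta)+(iV,f_\eps(V))+(if_\eps(V),\eta)-\eps^{-2}(|v|^2-\rho^2)q .
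\]
Since $q=(iV,v)$, equation \eqref{veq} implies
\begin{equation}\label{wake}
\partial_t\Psi-\Delta\Psi=\sum\nolimits_k\dha_k\cdot K_k+\cE,\qquad\Psi|_{\partial D}=0,\quad\Psi(0)=0 .
\end{equation}
Here $\cE=\cE_1+\cE_2-2\diverg(i\nabla V,\eta)+(\rho^2-1)\sum_k\dha_k\cdot K_k$, with
\begin{align*}
\cE_1&=\nabla\rho^2\cdot\nabla(\theta+\Phi)+S(1-(V,v))+\big(\mu-\eps^{-2}(|v|^2-\rho^2)\big)q+(if_\eps(V)+i\partial_tV,\eta),\\
\cE_2&=2(V,\nabla\Phi\cdot\nabla\eta)+(iV,\mathcal J).
\end{align*}
Near $\ha_k$ we have $\nabla\rho\cdot\nabla\theta=\nabla\rho\cdot\nabla h_k$. By \eqref{ansatz} and \eqref{coeff}--\eqref{speed}, the four terms of $\cE_1$ have $L^1$ norms $O(\eps)$, $O(\eps)$, $O(\eps^{-2}R^4)$ and $O(\vt^{-3}R^2)$. So $\|\cE_1\|_{L^1}=O(\eps)$. Also $\|\cE_2\|=O(R)$.

Next, $(i\nabla V,\eta)=(ie^{i\theta},\eta)\nabla\rho-(V,\eta)\nabla\theta$. We use this outside the balls $B_\eps(\ha_k)$, and $|\nabla V|\le C/\eps$ inside them. This gives $\|(i\nabla V,\eta)\|_{L^1}\lesssim\eps\|\eta\|_X=O(\eps R)$. Finally,
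\[
(\varrho_\eps^2-1)\frac{y^\perp}{|y|^2}=\nabla^\perp\int_{|y|}^\infty(1-\varrho_\eps^2)\frac{ds}s .
\]
So $(\rho^2-1)K_k=\diverg H+H'$, with $\|H\|_{L^1}+\|H'\|_{L^1}\lesssim\eps^2$. The heat semigroup bounds now give
\begin{equation}\label{E}
\big[\|e^{r^2\Delta/2}\cE\|\big]\lesssim\frac\eps r+R+\frac{\eps R}{r^2}+\frac{\eps^2\vt^{-3}}{r^2}\lesssim\vt .
\end{equation}

\emph{Step 4: the force balance.}
We test \eqref{veq} with $Y_j=\partial_{a_j}V=(\partial_{a_j}\rho-i\rho K_j)e^{i\theta}$, which vanishes on $\partial D$. Near $\ha_k$, put $A_k=\nabla(h_k+\Phi)$. There,
\[
e^{-i\theta}\big(f_\eps(V)+2i\nabla\Phi\cdot\nabla V\big)=-2d_k\rho\,A_k\cdot y^\perp/|y|^2+2iA_k\cdot\nabla\rho
\]
up to a real function of size $\lesssim1$. Away from the vortices the left-hand side is real and $\partial_{a_j}\rho=0$. Since $\|\nabla\rho\|_{L^1}\le C\eps$, we find
\[
\langle f_\eps(V)+2i\nabla\Phi\cdot\nabla V,Y_j\rangle=-d_j\int\frac{(\varrho_\eps^2)'(|y|)}{|y|}A_j^\perp\,dy+O(\eps)=-2\pi d_jA_j^\perp(\ha_j)+O(\eps/R).
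\]
The terms containing $\eta$ are small:
\begin{gather*}
\langle\mathcal L\eta,Y_j\rangle=\langle\eta,\partial_{a_j}f_\eps(V)\rangle=O(R^2/\eps),\qquad\langle\mathsf N(\eta),Y_j\rangle=O(R^4/\eps^3),\\
\langle2i\nabla\Phi\cdot\nabla\eta+\mathcal J,Y_j\rangle=O(R).
\end{gather*}
In the terms $\mu v$ and $iSv$, and inside $\mu$, we replace $v$ by $V$ at the cost $O(R^2/\eps)$. Near $\ha_j$ we have $(V,Y_j)=\frac12\nabla(1-\rho^2)$, and this function vanishes elsewhere. An integration by parts then bounds the $\mu$-term by $O(\eps)$. The $S$-term is $\langle S,\rho^2K_j\rangle=\langle S,K_j\rangle+O(\eps/R)$. With \eqref{gradW} and \eqref{K}, we arrive at
\begin{equation}\label{force}
\langle\partial_tv,Y_j\rangle=F_j+\langle\partial_t\psi,K_j\rangle+O(\vt),\qquad F_j=-\partial_{a_j}W(\ha)-2\pi d_j\nabla^\perp\phi(t,\ha_j).
\end{equation}

The left-hand side equals $\langle\partial_tV,Y_j\rangle+\frac d{dt}\langle\eta,Y_j\rangle+O(\vt^{11})$. Here $\langle\eta,Y_j\rangle=\langle\eta,e^{i\theta}\partial_{a_j}\rho\rangle-\langle q,K_j\rangle$. Let $K_j^r=e^{r^2\Delta}K_j$. Then
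\[
\langle\partial_t\psi,K_j\rangle+\tfrac d{dt}\langle q,K_j\rangle=\langle\partial_t\Psi,K_j^r\rangle+\tfrac d{dt}\langle\Psi,K_j-K_j^r\rangle+\langle q,\partial_tK_j^r\rangle-\langle\psi,\partial_t(K_j-K_j^r)\rangle .
\]
By \eqref{K}, $\|\partial_aK_j^r\|\le C/r$ and $\langle\varphi,K_j-K_j^r\rangle=2\pi d_j\int_0^{r^2}\nabla^\perp e^{s\Delta}\varphi(\ha_j)\,ds$. With \eqref{heat}, the last two terms are thus $O(r\vt^{-3})$. For the same reason, the quantity
\[
\sigma_j=\langle\Psi,K_j-K_j^r\rangle-\langle\eta,e^{i\theta}\partial_{a_j}\rho\rangle
\]
satisfies $|\sigma_j|\lesssim r^2+r\|\eta\|_X$. So $\kappa[\sigma_j]\lesssim\vt$, and $\sigma_j(0)=0$.

Denote the sum on the left of \eqref{mem} by $\mathcal I_j[a]$. Equation \eqref{wake}, Duhamel's formula and \eqref{E} give
\[
\langle\partial_t\Psi,K_j^r\rangle=\sum\nolimits_k\langle\dha_k\cdot K_k,K_j^r\rangle-\mathcal I_j[\ha]+O(\vt).
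\]
The total coefficient of $\dha_k$ in \eqref{force} is therefore
\[
\int_D\partial_{a_j}\rho\otimes\partial_{a_k}\rho+\big((\rho^2-1)K_j+K_j-K_j^r\big)\otimes K_k .
\]
The field $K_j-K_j^r$ equals $d_je^{-|y|^2/4r^2}y^\perp/|y|^2$ up to an error $Cr^2$. The terms with two singular factors at the same vortex add up to $\delta_{jk}mI$, and the others are at most $Cr$. We conclude that
\begin{equation}\label{weak}
m\dha_j+\mathcal I_j[\ha]=F_j+\dot\sigma_j+O(\vt).
\end{equation}

\emph{Step 5: closing the bootstrap.}
We apply the average $F\mapsto\overline F$ to \eqref{weak}. We have $\overline{\dot\sigma_j}=\kappa(\sigma_j-\overline{\sigma_j})=O(\vt)$. By \eqref{eta}, $|\ha(t-s)-a(t)|\lesssim R^2+s$. The spatial gradient of $\Gamma_{jk}$ is at most $C(s+r^2)^{-3/2}$. Hence $\overline{\mathcal I_j[\ha]}=\mathcal I_j[a]+O(\vt^{-3}R^2/r)$, and
\begin{equation}\label{strong}
m\dot a_j+\mathcal I_j[a]=\overline{F_j}+O(\vt).
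\end{equation}
Before $t_0$, the first term in \eqref{split} does not contribute for $k\ne j$. Lemma~\ref{volterra} gives $[\dot a]\le C(\Lambda+[\dot a])/m$, so $[\dot a]\le\Lambda$.

By \eqref{wake} and \eqref{E}, $\Delta P^{1/2}\Psi(t)$ equals
\[
\sum\nolimits_k\int_0^t\Delta e^{(t-s+R^2/2)\Delta}K_k(s)\cdot\dha_k(s)\,ds
\]
up to $O(\vt)$ in $L^2$. We insert $\dha=\dot a+R^2\ddot a$ and integrate by parts in the second term. By \eqref{K} and \eqref{speed}, the term in which the derivative falls on $K_k$ is $O(R\vt^{-3})$. The remaining terms are bounded by $CL[\dot a]$. Thus $[\|\Delta P^{1/2}\Psi\|]\le CL\Lambda$. Since also $\|\tilde\eta\|\lesssim R^2=\eps^{17/10}$, all three inequalities in \eqref{boot} are strict.

\emph{Step 6: conclusion.}
By \eqref{noise} and \eqref{eta}, $\overline{F_j}$ differs from $-\partial_{a_j}W(a)-2\pi d_j\nabla^\perp\phi(t,a_j)$ by $\lesssim R^{2/3}+e^{-\kappa t}$. So \eqref{strong} implies \eqref{mem}.

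Since $|\nabla\eta|\le C/\eps$, interpolation gives $\|\eta\|_\infty^2\le C\|\eta\|/\eps\lesssim\vt^{14}$. Furthermore,
\[
(iu_\eps,\nabla u_\eps)=|u_\eps|^2\nabla\Phi+e^{2\zeta}\big(\rho^2\nabla\theta+\nabla q+(i\eta,2\nabla V+\nabla\eta)\big).
\]
This differs from $\nabla\theta+\nabla(\Phi+e^{2\zeta}q)$ by a field of $L^1$ norm $\lesssim\vt^{14}$. We take half of the curl and recall that $|\ha-a|\lesssim R^2$ and $|\zeta|\lesssim\eps$. This proves \eqref{close}.
\end{proof}

\section{A free vortex in the thermal field}\label{sec:free}

In this section we study the singular part of \eqref{mem} for one vortex. Let $\omega$ be a space-time white noise on $[0,t_*]\times\R^2$, relative to some filtration. It represents the noise seen from the vortex. We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable. Until the end of Step~2 in the proof of Proposition~\ref{free}, the constants $C$ are absolute.

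\subsection{The equation and its linearization}
For $v\in L^2(0,t_*;\R^2)$, put $x_t=\int_0^tv$ and $x_{s,t}=x_t-x_s$. For $s\le t$, let $H=H^{\rm w}+H^{\rm n}$, where
\[
H^{\rm w}(t,s,z)=\int_0^s\Gamma(t-s',z-x_{s'})v(s')\,ds',\quad H^{\rm n}(t,s,z)=\int_0^s\!\!\int\Xi(t-s',z-x_{s'}-y)\,\omega(dy,ds').
\]
The field $H$ is divergence free in $z$. We define $H^{\rm n}$ pathwise, by integrating by parts in $s'$. It is then a smooth function of $v$ and of the Wiener path of $\omega$ in $C_tH^{-2}_{\rm loc}$. For adapted $v$ it agrees with the It\^o integral. We set
\[
\cF(v,\omega)(t)=mv(t)+H(t,t,x_t).
\]
Let $e\in L^2(dt)$ and $f\in L^2(dt\,dy)$. Since $x_{s',t}$ varies by $\int_{s'}^te$, Fubini's theorem shows that the derivative of $\cF$ in the direction $(e,f)$ is $\cM e+\cS f$, where
\begin{gather*}
\cM e(t)=me(t)+\int_0^t\cK(t,s)e(s)\,ds,\qquad\cK(t,s)=\Gamma(t-s,x_{s,t})+\nabla H(t,s,x_t),\\
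\cS f(t)=\int_0^t\!\!\int\Xi(t-s,x_{s,t}-y)f(s,y)\,dy\,ds .
\end{gather*}

We use three controls. The first is the Schur norm on $[0,t_1]$,
\[
\|\cK\|_{{\rm S},t_1}=\sup_{t\le t_1}\int_0^t|\cK(t,s)|\,ds+\sup_{s\le t_1}\int_s^{t_1}|\cK(t,s)|\,dt,
\]
which bounds the operator norm on $L^2(0,t_1)$.

The second is a rough path norm. With the area $A_{s,t}=\int_s^tx_{s,s'}\wedge dx_{s'}$, let
\[
\|x\|_{{\rm R},t_1}=\sup\Big\{\frac{|x_{s,t}|}{\sqrt{t-s}},\ \frac{|A_{s,t}|}{t-s}\ :\ 0\le s<t\le t_1,\ t-s\le1\Big\}.
\]
The derivative of $A_{s,t}$ in the direction $e$ is $\int_s^t(e(s')\wedge x_{s',t}+x_{s,s'}\wedge e(s'))\,ds'$. So, as long as $\|x\|_{{\rm R},t_1}\le2$, each of these ratios is $C$-Lipschitz in $v\in L^2$. Under the same condition, the basic estimate for rough integrals (\cite{FH}, Theorem~4.4, applied to the path $(t,x_t)$) gives, for $t-s\le1$,
\begin{equation}\label{rough}
\Big|\int_s^t\varphi(s',x_{s'})\,dx_{s'}\Big|\le C\|\varphi\|_{C^2}\big(|x_{s,t}|+|A_{s,t}|+(t-s)^{3/2}\big).
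\end{equation}

The third controls the noise. For $h=2^i\delta^2\le1$, $i\ge0$, let $X_h(\bar t,\bar z)$ be the supremum of $h^{(j+1)/2}|\nabla^jH^{\rm n}(t,s,z)|$ over
\[
j\le2,\qquad0\le s\le t\le t_*,\qquad h\le t-s+\delta^2\le2h,\qquad|t-\bar t|\le2h,\qquad|z-\bar z|\le3\sqrt h .
\]
We put $\cN=\cN(v,\omega)=\sup\{\sum_hX_h(\bar t,\bar z):0\le\bar t\le t_*,\ |\bar z|\le1/\delta\}$.

\begin{lemma}\label{gauss}
For $f\in L^2(dt\,dy)$ we have $\cN(v,f)\le C\sqrt{TN}\|f\|$. If $v$ is adapted, then $\|\cN(v,\omega)\|_N\le C\sqrt TN$.
\end{lemma}

\begin{proof}
The shift by $x_s$ preserves $\|f\|$. For adapted $v$ it preserves the law of $\omega$, by L\'evy's characterization. So we may take $v=0$. Put $\varsigma=|s'-\bar t|+|y-\bar z|^2$. By \eqref{kernels}, with $f$ in place of $\omega$,
\[
\sum_hX_h\le C\sqrt T\iint\sum_h\frac{h^{1/2}}{(h+\varsigma)^{3/2}}|f|\le C\sqrt T\iint\min\Big\{\frac1{\delta^2+\varsigma},\frac1{\varsigma^{3/2}}\Big\}|f|\le C\sqrt{TN}\|f\| .
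\]
This is the first claim. It also says that $\sum_hX_h(\bar t,\bar z)$ is a $C\sqrt{TN}$-Lipschitz function of the white noise.

After parabolic rescaling by $h$, the field in the definition of $X_h$ is a Gaussian field on a set of bounded diameter. Its variance is at most $CT$, and the variance of its increments is at most $CT$ times the distance. Dudley's bound gives $\E X_h\le C\sqrt T$. Gaussian concentration then gives $\|\sum_hX_h\|_N\le C\sqrt TN$. The same holds if the ranges of $t-\bar t$ and $z-\bar z$ are doubled. We may therefore restrict $(\bar t,\bar z)$ to a grid with $e^{CN}$ points. The maximum over this grid costs a factor $e^C$ in $L^N$.
\end{proof}

\begin{lemma}\label{lin}
Suppose that $\|x\|_{{\rm R},t_1}\le2$. Then the following holds on $[0,t_1]$.
\begin{enumerate}
\item[(a)] $|\nabla^jH^{\rm w}(t,s,z)|\le C(t-s+r^2)^{-(j+1)/2}$ for $j\le2$.
\item[(b)] $\|\cS f\|\le C\sqrt{TN}\|f\|$.
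\item[(c)] The derivative of $\cK$ in the direction $(e,f)$ has Schur norm at most $C(L+\cN)\|e\|+C\sqrt{TN}\|f\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We split the integral into the pieces on which $t-s'+r^2\in[h,2h]$, with $h$ dyadic. By \eqref{kernels} and the parabolic rescaling of \eqref{rough}, such a piece is at most $Ch^{-(j+1)/2}$. These bounds form a geometric series.

(b) Let $\beta(\xi)=\int_0^1|\widehat\Xi(s,\xi)|\,ds$. By \eqref{kernels}, $\|\beta\|^2\le CTN$. A translation does not change the modulus of the Fourier transform. Plancherel's theorem in $y$ and Young's inequality in time give $\|\cS f\|\le C\int\beta(\xi)\|\widehat f(\cdot,\xi)\|_{L^2(dt)}\,d\xi\le C\|\beta\|\|f\|$.

(c) The derivative of $\cK(t,s)$ in the direction $e$ is
\[
\nabla\Gamma(t-s,x_{s,t})\int_s^te+\int_0^s\nabla\Gamma(t-s',x_{s',t})e(s')\,ds'+\int_0^t\nabla^2H(t,\min\{s,s'\},x_t)e(s')\,ds' .
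\]
It vanishes for $t-s\ge1$. By (a) and the Cauchy-Schwarz inequality, the terms without $H^{\rm n}$ are at most $C\|e\|/(t-s+r^2)$. Their Schur norm is at most $CL\|e\|$.

If $t-s+\delta^2\in[h,2h]$, the term with $H^{\rm n}$ is at most $C\|e\|\sum_{h'\ge h}X_{h'}/h'$. Since $|x_{s,t}|\le3\sqrt h$, we may evaluate $X_{h'}$ either at $(t,x_t)$ or at $(s,x_s)$. We make the first choice when integrating in $s$, and the second when integrating in $t$. Both integrals are at most $C\|e\|\sum_h\sum_{h'\ge h}X_{h'}h/h'\le C\cN\|e\|$. In the same way, the derivative in the direction $f$ has Schur norm at most $C\cN(v,f)$, and Lemma~\ref{gauss} applies.
\end{proof}

\subsection{The invariance principle}
The \emph{free vortex} is the solution $v$ of $\cF(v,\omega)=0$. This Volterra equation has a unique local continuous solution, which is adapted and depends smoothly on the Wiener path. Put
\[
\cZ_t=\max\big\{\|x\|_{{\rm R},t},\ (2/m)\|\cK-k_0I\|_{{\rm S},t}\big\},\qquad\lambda=\sqrt{TN}/L=\sqrt{\gamma T/L},
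\]
where $k_0$ stands for $k_0(t-s)$. The process $\cZ$ is continuous and nondecreasing, and $\cZ_0=0$. While $\cZ\le2$, the equation sees the noise only in a fixed ball and grows linearly in $v$. So the solution exists until $\cZ$ reaches $2$. After that time we set $v=0$ and $\cZ=2$.

We also define
\[
M_t=\int_0^t\!\!\int\Xi_*(-y)\,\omega(dy,ds),\qquad\Xi_*=\int_0^\infty\Xi(s,\cdot)\,ds=2\pi\sqrt{2T}\,\nabla^\perp\mathsf g_{\delta^2}.
\]
The function $\mathsf g_{\delta^2}$ is radial, and $\|\nabla\mathsf g_{\delta^2}\|^2=N/2\pi+O(1)$. So $M$ is a planar Brownian motion, with variance $\nu_\eps=2\pi TN+O(1)$ per component and unit time.

\begin{proposition}\label{free}
Let $\gamma(1+\sqrt T)\le c_0$. The event $\mathcal G=\{\cZ_{t_*}<1/2\}$ has probability at least $1-2e^{-N}$. Moreover:
\begin{enumerate}
\item[(i)] $\sup\{|x_{s,t}|+|A_{s,t}|:s\le t\le t_*,\ t-s\le1\}\to0$ in probability.
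\item[(ii)] For deterministic $t_1\le t_*$, the function $E(s)=(m-\pi L)I+\int_s^{t_1}\cK(t,s)\,dt$ satisfies $\E\big[\mathbf 1_{\mathcal G}\|E\|^2_{L^2(0,t_1)}\big]\le CL^2$.
\item[(iii)] $\sup_{t\le t_*}|x_t+M_t/(\pi L)|\to0$ in probability.
\end{enumerate}
\end{proposition}

The role of $E$ is explained by the identity
\begin{equation}\label{response}
\int_0^{t_1}\cM e=\pi L\int_0^{t_1}e+\int_0^{t_1}Ee .
\end{equation}

\begin{proof}
\emph{Step 1: sensitivity and symmetry.}
Let $\mathrm D$ be the derivative with respect to $\omega$ in the directions $f\in L^2$. We use the Gaussian Poincar\'e inequality \cite{Pi},
\begin{equation}\label{poincare}
\|Y-\E Y\|_p\le C\sqrt p\,\big\||\mathrm DY|\big\|_p,\qquad p\ge2,
\end{equation}
for locally Lipschitz functions $Y$ of the Wiener path. On $\{\cZ_t\le1\}$, \eqref{k0} gives $\langle\cM e,e\rangle\ge\frac m2\|e\|^2$ in $L^2(0,t)$. Since $\cM(\mathrm Dv[f])=-\cS f$, Lemma~\ref{lin} yields on this event
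\begin{equation}\label{sens}
\|\mathrm Dv[f]\|_{L^2(0,t)}\le C\lambda\|f\|,\qquad|\mathrm D\cZ_t|\le C\lambda(1+\cN/L).
\end{equation}

For an orthogonal matrix $O$, the noise $(\det O)\,\omega(O^{-1}dy,ds)$ has the law of $\omega$. This substitution replaces $v$ by $Ov$, $A$ by $(\det O)A$, $M$ by $OM$, and $\nabla H(t,s,x_t)$ by its conjugate under $O$. It leaves $\cZ$ unchanged.

\emph{Step 2: the event $\mathcal G$.}
Let $s<s'\le t$ with $s'-s\le1$. Let $Y$ be $A_{s,s'}/(s'-s)$ or a component of $x_{s,s'}/\sqrt{s'-s}$. Then $Y\chi(\cZ_t)$ is bounded by one, and it has mean zero by symmetry. By \eqref{poincare} with $p=N$, \eqref{sens} and Lemma~\ref{gauss},
\[
\|Y\chi(\cZ_t)\|_N\le C\sqrt N\lambda(1+\gamma\sqrt T)\le C\gamma\sqrt T\le Cc_0 .
\]
Let $s,s',t$ range over a grid of mesh $\Lambda^{-10}$. This gives at most $e^{CN}$ variables. If $c_0$ is small, Markov's inequality shows that, with probability at least $1-2e^{-N}$, all of them satisfy $|Y|\chi(\cZ_t)\le1/16$, and $\cN\le C\sqrt TN$.

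On this event, suppose that $\cZ_t\le1/2$. On $[0,t]$ the noise term in $\cF$ is at most $\cN/\delta\le\Lambda$. Lemma~\ref{volterra} and continuity give $|v|\le\Lambda$ there. So the ratios in $\|x\|_{{\rm R},t}$ are $o(1)$ for intervals shorter than $\Lambda^{-3}$. For longer intervals they differ by $o(1)$ from ratios on the grid. Thus $\|x\|_{{\rm R},t}\le1/4$.

Next, $|v|\le\Lambda$, \eqref{kernels} and Lemma~\ref{lin}(a) give
\[
|\Gamma(t'-s,x_{s,t'})-k_0(t'-s)I|+|\nabla H^{\rm w}(t',s,x_{t'})|\le C\min\big\{\Lambda(t'-s)^{-1/2},(t'-s)^{-1}\big\}\mathbf 1_{t'-s\le1}
\]
for $s<t'\le t$. These terms have Schur norm at most $CN$. The Schur norm of $\nabla H^{\rm n}$ is at most $C\cN$. Hence $(2/m)\|\cK-k_0I\|_{{\rm S},t}\le C\gamma(1+\sqrt T)\le1/4$. So $\cZ_t\le1/2$ implies $\cZ_t\le1/4$, and $\mathcal G$ occurs by continuity.

\emph{Step 3: proof of (i).}
From now on, constants may depend on the fixed data. Let $\chi_*=\chi(\cZ_{t_*})$. It equals one on $\mathcal G$, where $\mathrm D\chi_*=0$. If $\E[\chi_*Y]=0$, then \eqref{poincare}, \eqref{sens} and H\"older's inequality give, for fixed $p$,
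\begin{equation}\label{cut}
\|\chi_*Y\|_p\le C\big\|\chi_*|\mathrm DY|\big\|_p+Ce^{-N/4p}\|Y\mathbf 1_{\cZ_{t_*}\le1}\|_{2p}.
\end{equation}
In our applications the last term is negligible, because $e^{-N/4p}$ is a power of $\eps$. In particular,
\begin{equation}\label{moments}
\|\chi_*x_{s,t}\|_p\le C\lambda\sqrt{t-s}\quad(s\le t\le t_*),\qquad\|\chi_*A_{s,t}\|_p\le C\lambda\quad(t-s\le1).
\end{equation}
A grid of mesh $1/L$ has $O(L^3)$ pairs of points at distance at most one. With $p=8$, the maximum in (i) over these pairs is $O(L^{-1/8})$ in probability. On $\mathcal G$, the passage to arbitrary pairs costs $O(L^{-1/2})$, because $A_{s,t}=A_{s,s'}+A_{s',t}+x_{s,s'}\wedge x_{s',t}$.

\emph{Step 4: proof of (ii).}
Let $Y=\int_s^{t_1}\nabla H(t,s,x_t)\,dt$. The matrix $\E[\chi_*Y]$ commutes with all orthogonal matrices. Its trace vanishes, since $H$ is divergence free. Hence it is zero. On $\{\cZ_{t_*}\le1\}$ we have $|Y|\le CL$. By Lemma~\ref{lin}(c) and its proof, also $|\mathrm DY|\le C\lambda(L+\cN)$. So \eqref{cut} gives $\|\chi_*Y\|_2\le C\sqrt L$. By \eqref{kernels} and \eqref{moments},
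\[
\Big\|\chi_*\int_s^{t_1}|\Gamma(t-s,x_{s,t})-k_0(t-s)I|\,dt\Big\|_2\le C\lambda L\le C\sqrt L .
\]
With \eqref{k0}, we get $\|\chi_*E(s)\|_2\le C\sqrt L$ for $s\le t_1-1$. For the remaining $s$ we use $\chi_*|E(s)|\le CL$. Thus $\E[\chi_*^2\|E\|^2]\le CL^2$.

\emph{Step 5: proof of (iii).}
Let $Y=\pi Lx_{t_1}+M_{t_1}$. By symmetry, $\E[\chi_*Y]=0$. We apply \eqref{response} to $e=\mathrm Dv[f]$ and obtain
\begin{gather*}
\mathrm DY[f]=-\int_0^{t_1}Ee+\int_0^{t_1}\!\!\int\Upsilon(s,y)f(s,y)\,dy\,ds,\\
\Upsilon(s,y)=\Xi_*(-y)-\int_s^{t_1}\Xi(t-s,x_{s,t}-y)\,dt .
\end{gather*}
For $s\ge t_1-1$ we have $\|\Upsilon(s)\|^2\le C\|\beta\|^2\le CL$. For the other $s$,
\[
|\widehat\Upsilon(s,\xi)|\le\int_s^{s+1}|x_{s,t}|\,|\xi|\,|\widehat\Xi(t-s,\xi)|\,dt .
\]
By \eqref{kernels}, $\int|\xi||\widehat\Xi(t,\xi)|\,dt\le C$ and $\int|\xi||\widehat\Xi(t,\xi)|\,d\xi\le C(t+\delta^2)^{-2}$. The Cauchy-Schwarz inequality in $t$ and \eqref{moments} give
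\[
\E\big[\chi_*^2\|\Upsilon(s)\|^2\big]\le C\int_s^{s+1}\frac{\E[\chi_*^2|x_{s,t}|^2]}{(t-s+\delta^2)^2}\,dt\le C\lambda^2N\le C .
\]
Together with Step~4 and \eqref{sens}, this shows $\E[\chi_*^2|\mathrm DY|^2]\le CL$. By \eqref{cut},
\[
\big\|\chi_*\big(x_{t_1}+M_{t_1}/(\pi L)\big)\big\|_2\le CL^{-1/2}.
\]
By \eqref{moments} and Kolmogorov's criterion, the processes $\tau\mapsto\chi_*x_{L\tau}$ are tight in $C([0,\tau_*])$. So are the processes $\tau\mapsto M_{L\tau}/L$. The convergence is therefore uniform.
\end{proof}

\section{Convergence to the Langevin dynamics}\label{sec:limit}

We write $O_\pP$ and $o_\pP$ for orders of magnitude in probability.

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $\ell$ with $\mathcal C\subset\cA_{2\ell}$. Let $a$ and $t_0$ be as in Theorem~\ref{memory}, and keep $a$ constant after $t_0$.

\emph{Step 1: the Brownian motions.}
We extend $\cB^2$ independently to $\R^2\setminus D$ and define $\omega_j$ by
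\[
\iint f(s,y)\,\omega_j(dy,ds)=d_j\iint f(s,y-a_j(s))\,\cB^2(dy,ds).
\]
Since $a_j$ is adapted, $\omega_j$ is a space-time white noise. Let $v_j$, $x^j$, $\cM_j$ and $M^j$ be the objects of Section~\ref{sec:free} for the free vortex driven by $\omega_j$. The martingale $M^j$ only uses $\cB^2$ in the ball $B_\ell(a_j(s))$. These balls are disjoint and lie in $D$. By L\'evy's characterization, the processes
\[
B_j^\eps(\tau)=-M^j_{L\tau}/\sqrt{L\nu_\eps}
\]
are independent standard planar Brownian motions. By Proposition~\ref{free}(iii),
\begin{equation}\label{BM}
\sup_{\tau\le\tau_*}\big|x^j_{L\tau}-\sqrt{2\gamma T/\pi}\,B_j^\eps(\tau)\big|=o_\pP(1).
\end{equation}

Let $\phi^{\rm reg}$ be defined as in \eqref{phi}, with the kernel $p^D-\mathsf p$. For $t\le t_0$, equation \eqref{mem} reads $\cF(\dot a_j,\omega_j)=-\partial_{a_j}W(a)+\mathsf h_j$, where
\[
\mathsf h_j=-2\pi d_j\nabla^\perp\phi^{\rm reg}(t,a_j)-\sum_k\int_0^t\Gamma^{\rm reg}_{jk}(t-s;a_j(t),a_k(s))\,da_k(s)+\mathsf e_j .
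\]
Put $e_j=\dot a_j-v_j$. Let $t'$ be the minimum of $t_0$ and the first time at which $\max_j\|e_j\|_{L^2(0,t)}=L^{-1/4}$. We work on the intersection of the $n$ events $\mathcal G$. On $[0,t']$, the paths with velocities $v_j+\alpha e_j$, $\alpha\in[0,1]$, have rough path norm less than one. By Proposition~\ref{free}(i), their increments and areas over intervals of length at most one are uniformly $o_\pP(1)$.

\emph{Step 2: the regular forces.}
We claim that
\begin{equation}\label{h}
\|\mathsf h_j\|_{L^2(0,t')}=O_\pP(\sqrt L),\qquad\sup_{t\le t'}\Big|\int_0^t\mathsf h_j\Big|=o_\pP(L).
\end{equation}
This is clear for $\mathsf e_j$. In the memory term, we apply \eqref{rough} on intervals of length $1/k$ and use the exponential decay of $\Gamma^{\rm reg}$. This gives the bound $Ck\,o_\pP(1)+Ck^{-1/2}$ for every fixed $k$. So this term is uniformly $o_\pP(1)$.

The kernel of $\phi^{\rm reg}$ is smooth and decays exponentially. The It\^o isometry and the Sobolev embedding give, for $k\ge1$,
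\[
\E\|\phi^{\rm reg}(t)\|^2_{C^2(D_{2\ell})}\le C,\qquad\E\Big\|\int_t^{t+k}\phi^{\rm reg}\Big\|^2_{C^1(D_{2\ell})}\le Ck .
\]
The first bound proves the first part of \eqref{h}. For the second part we split $[0,t]$ into blocks of length $k$ and freeze $a_j$ on each block. Freezing costs $kL\,o_\pP(1)$. The complete blocks contribute $O_\pP(Lk^{-1/2})$, and the last block contributes $O_\pP(\sqrt{kL})$. Since $k$ is arbitrary, \eqref{h} follows.

\emph{Step 3: linear response.}
Since $\cF(v_j,\omega_j)=0$, on $[0,t']$ we have
\[
\widetilde\cM_je_j=-\partial_{a_j}W(a)+\mathsf h_j ,
\]
where $\widetilde\cM_j$ is the average over $\alpha\in[0,1]$ of the operators $\cM$ at $v_j+\alpha e_j$. Each of these velocities is adapted. Lemma~\ref{lin}(c) and Lemma~\ref{gauss} give
\[
\|\widetilde\cM_j-\cM_j\|_{L^2\to L^2}\le CL^{-1/4}\Big(L+\int_0^1\cN(v_j+\alpha e_j,\omega_j)\,d\alpha\Big)=O_\pP(L^{3/4}).
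\]
As $\langle\cM_je,e\rangle\ge\frac m2\|e\|^2$, \eqref{h} implies $\|e_j\|_{L^2(0,t')}=O_\pP(L^{-1/2})$. Hence $t'=t_0$ with probability tending to one.

Fix $\tau\le\tau_*$. On the event $\{L\tau\le t'\}$, \eqref{response} and Proposition~\ref{free}(ii) yield
\[
\pi L\int_0^{L\tau}e_j=\int_0^{L\tau}\widetilde\cM_je_j+O_\pP(L^{3/4})=-\int_0^{L\tau}\partial_{a_j}W(a)\,dt+o_\pP(L).
\]
After division by $L$, both integrals are H\"older-$\frac12$ in $\tau$, with constant $O_\pP(1)$. So the error is uniform in $\tau$. With \eqref{BM}, we obtain
\[
a_j(L\tau)=a_j^0-\frac1\pi\int_0^\tau\partial_{a_j}W(a(L\tau'))\,d\tau'+\sqrt{\frac{2\gamma T}\pi}\,B_j^\eps(\tau)+o_\pP(1),
\]
uniformly for $L\tau\le t_0$.

The gradient of $W$ is Lipschitz on $\cA_\ell$. By Gronwall's lemma, $a(L\tau)-b^\eps(\tau)=o_\pP(1)$ uniformly for $\tau\le\min\{\tau^\eps,t_0/L\}$. On this interval $b^\eps$ stays in $\cA_{2\ell}$, and the increments of $a$ over unit times are $o_\pP(1)$. This excludes the last two alternatives of Theorem~\ref{memory}. So $t_0\ge L\tau^\eps$ with probability tending to one, and the theorem follows from \eqref{close}.
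\end{proof}

\begin{proof}[Proof of Corollary~\ref{gibbs}]
Let $z_j$ be the image of $a_j$ under a Riemann map onto the unit disc. The formula for $W$ in \cite{BBH}, Chapter~I, together with the Neumann function of the disc, gives
\[
W=-\pi\sum_{j\ne k}\log|z_j-z_k|-\pi\sum_{j,k}\log|1-z_j\bar z_k|+O(1).
\]
Since $\gamma T\le\pi$, it follows that $e^{-W/\gamma T}\le C\min_j\dist(a_j,\partial D)$. Logarithmic cutoffs in the variables $\dist(a_j,\partial D)$ and $|a_j-a_k|$ thus give compactly supported functions $\varphi_i\to1$ on $\cA$ with $\int|\nabla\varphi_i|^2e^{-W/\gamma T}\to0$. So the Dirichlet form of \eqref{SDE} is recurrent (\cite{FOT}, Theorem~1.6.3).

The diffusion is elliptic with smooth coefficients, and $\cA$ is connected. Hence it does not explode from any starting point. Its invariant measure $e^{-W/\gamma T}da$ is finite, so its law converges to the normalization of this measure as $\tau\to\infty$. It remains to let $\mathcal C$ exhaust $\cA$ in Theorem~\ref{main}.
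\end{proof}

\end{document}
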